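# Length spectra, volume and smooth structures

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

By a theorem of Farrell and Jones ([F-J2]), closed negatively curved manifolds of dimension $n\ge5$ with isomorphic fundamental groups are homeomorphic. They need not be diffeomorphic ([F-J1]), or even PL homeomorphic ([On]); see [F-J-O] for a survey. We show that the lengths of closed geodesics detect these exotic structures, with one possible exception in even dimensions.

The *marked length spectrum* of a closed negatively curved manifold $M$ records the length of the closed geodesic in each conjugacy class of $\pi_1(M)$. We say that $M$ and $N$ have the same marked length spectrum, with *marking* $\Psi$, if $\Psi:\pi_1(M)\to\pi_1(N)$ is an isomorphism which preserves these lengths. Burns and Katok ([B-K]) conjectured that $\Psi$ is then induced by an isometry. This is known for surfaces ([C], [O]) and for nearby metrics ([G-L]).

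Hamenstädt ([H3], Theorem A) proved that $M$ and $N$ have the same volume, provided that the Anosov splitting for $M$ is of class $C^1$. Together with [B-C-G] this settles the conjecture for locally symmetric $M$. Butt ([B]) gave a quantitative version for splittings of class $C^{1+\alpha}$. Equality of the volumes without a regularity hypothesis is listed as an open problem in [C-K].

Our main result needs no hypothesis on the splitting, and it recovers the smooth manifold together with its volume element. Let $\Theta_n$ be the finite group of homotopy $n$-spheres ([K-M]) and let $\chi(M)$ be the Euler characteristic. In Section 4 we prove:

**Theorem A:** *Let $M$ and $N$ be closed negatively curved $n$-manifolds with the same marked length spectrum, with marking $\Psi$. Then $M$ and $N$ have the same volume. Moreover:*

*a) If $n$ is odd, then $\Psi$ is induced by a volume preserving diffeomorphism $M\to N$.*

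*b) If $n\ge6$ is even, then $\Psi$ is induced by a diffeomorphism $M\#\Sigma\to N$ for some $\Sigma\in\chi(M)\cdot\Theta_n$. If $\chi(M)\cdot\Theta_n=0$, for instance if $n=6$ or $n=12$, then the conclusion of a) holds.*

*c) If $n=4$, then $\Psi\times{\rm Id}$ is induced by a volume preserving diffeomorphism $M\times S^1\to N\times S^1$.*

Homotopy spheres of dimension at least 5 are PL spheres, and $\chi$ is multiplicative in finite covers. This gives:

**Corollary:** *Closed negatively curved manifolds of dimension $n\ge5$ with the same marked length spectrum are PL homeomorphic. Corresponding finite covers whose degree is divisible by $|\Theta_n|$ are related by a volume preserving diffeomorphism.*

For example, let $M,N$ be one of the odd dimensional pairs of [F-J1], so that $M$ carries a hyperbolic metric and $N$ is homeomorphic but not diffeomorphic to $M$. By [H3], no negatively curved metric on $N$ has the marked length spectrum of the hyperbolic metric. By Theorem A, none has the marked length spectrum of any negatively curved metric on $M$.

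Theorem A falls short of the Burns–Katok conjecture. We do not construct an isometry, we cannot exclude the summand $\Sigma$ in b), and we cannot remove the factor $S^1$ in c).

The dynamical input for Theorem A is proved in Sections 2 and 3.

**Theorem B:** *A time preserving conjugacy between the geodesic flows of closed negatively curved manifolds is a $C^1$-diffeomorphism which preserves the canonical contact form and its differential.*

For surfaces this goes back to Feldman and Ornstein ([F-O]). For differentiable Anosov splittings it is due to Hamenstädt ([H2]); see also [G-R]. We use the idea from [H3] that the cross ratio is an integrated version of the symplectic form, but we never differentiate the cross ratio. In Section 2 we show that a conjugacy which is almost Lipschitz at one point and one small scale is $C^1$ near this point. In Section 3 we verify this condition almost everywhere for every ergodic measure. In Section 4 we restrict the conjugacy to the weak stable leaves. This yields a sphere of diffeomorphisms between the universal covers, which kills the smoothing obstruction over the unit tangent bundle.

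Throughout, manifolds are connected and metrics are smooth. We write $\tilde M$ for the universal cover, $P:T^1\tilde M\to\tilde M$ for the projection, $\Phi^t$ for the geodesic flow and $\omega$ for the canonical contact form. The same symbols are used on $M$. The Busemann function of $v\in T^1\tilde M$ is $\beta_v(x)=\lim_{t\to\infty}(d(x,P\Phi^tv)-t)$. The strong stable and strong unstable leaves of $v$ are
$$W^{ss}(v)=\{-\nabla\beta_v(x)\mid\beta_v(x)=0\},\qquad W^{su}(v)=\{\nabla\beta_{-v}(x)\mid\beta_{-v}(x)=0\}.$$

We use the following standard facts ([H-I], [K-H]). These leaves are smooth, with uniform local bounds. Busemann functions are convex. The Hessian of $\beta_v$ at $Pv$ is positive definite on $v^\perp$ and depends Hölder continuously on $v$. We fix a Hölder exponent $\alpha\in(0,1/4]$ which works for both $M$ and $N$.

Finally, if $M$ and $N$ have the same marked length spectrum, then there is a $\Psi$-equivariant homeomorphism $\Lambda:T^1\tilde M\to T^1\tilde N$ which commutes with the geodesic flows ([H1]). It descends to a time preserving conjugacy $T^1M\to T^1N$, and it maps strong stable and strong unstable leaves onto leaves of the same kind. Objects belonging to $N$ carry a prime where necessary.

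## 2. Cross ratios at small scales

For $v\in T^1\tilde M$ put $h_v=\beta_v+\beta_{-v}$. This function is nonnegative and vanishes along the geodesic of $v$. Its Hessian $B_v$ at $Pv$ has kernel $\mathbf Rv$. On $v^\perp$ it is an inner product, uniformly equivalent to the Riemannian one. From now on $|\cdot|$ denotes the norm of $B_v$ on $v^\perp$.

The map $dP$ identifies both $T_vW^{su}$ and $T_vW^{ss}$ with $v^\perp$. Then $B_v(p,q)$ is the Wronskian of the unstable Jacobi field with value $p$ and the stable Jacobi field with value $q$. Thus $B$ is the flow invariant pairing of $TW^{su}$ with $TW^{ss}$ given by $d\omega$.

The *coordinate at $v$* of a nearby point $w$ of $W^{su}(v)$ or $W^{ss}(v)$ is the orthogonal projection of $\exp_{Pv}^{-1}(Pw)$ to $v^\perp$. This defines smooth charts of uniform size on both leaves. They satisfy uniform bounds and depend continuously on $v$.

For $u\in W^{su}(v)$ and $s\in W^{ss}(v)$ near $v$, let $\Delta(u,s)$ be the unique number $t$ for which $\Phi^tW^{su}(s)$ meets $W^{ss}(u)$. Up to normalization this is the logarithm of the cross ratio of the four endpoints involved. It is preserved by time preserving conjugacies. The next lemma is a version of the estimate of Katok and Burns ([K-B]; see also [L]).

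**Lemma 2.1:** *If $u,s$ have coordinates $p,q$ at $v$, then, uniformly in $v$,*
$$\Delta(u,s)=-B_v(p,q)+O\big((|p|+|q|)^{2+\alpha}\big).$$

*Proof:* Let $G=\beta_u+\beta_{-s}$. At the foot point of the vector in $\Phi^tW^{su}(s)\cap W^{ss}(u)$, the convex function $G$ has value $t$ and gradient zero. Hence $\Delta(u,s)=\min G$. Since $\beta_{-u}=\beta_{-v}$ and $\beta_s=\beta_v$, we have $G=h_u+h_s-h_v$.

Put $\delta=|p|+|q|$ and use normal coordinates at $Pv$. The functions $h_u,h_s,h_v$ vanish together with their gradients at $Pu,Ps,Pv$ respectively. On a ball of radius $O(\delta)$ their Hessians equal $B_v+O(\delta^\alpha)$. Therefore on the disc $\{z\in v^\perp\mid |z|\le2\delta\}$ we have
$$G(z)=\tfrac12\big(|z-p|^2+|z-q|^2-|z|^2\big)+O(\delta^{2+\alpha})=\tfrac12|z-p-q|^2-B_v(p,q)+O(\delta^{2+\alpha}).$$

For small $\delta>0$ the minimum of $G$ on this disc is attained at an interior point, and it equals $-B_v(p,q)+O(\delta^{2+\alpha})$. At this point $\nabla G=\nabla\beta_u+\nabla\beta_{-s}$ is orthogonal to the disc. It is also orthogonal to $\nabla\beta_u-\nabla\beta_{-s}$, which is close to $-2v$ and hence transverse to the disc. So $\nabla G=0$, and the point is a global minimum. **q.e.d.**

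Let now $\Lambda$ be a time preserving conjugacy. Denote by $\varphi_v$ and $\psi_v$ its restrictions to $W^{su}(v)$ and $W^{ss}(v)$, written in the coordinates at $v$ and $\Lambda v$. By uniform continuity they are defined on balls of a fixed radius $r_0$, and they fix the origin. We apply Lemma 2.1 to both manifolds. If $r_0$ is small, we obtain a constant $K$ such that for all $v$ and all $|p|,|q|\le r_0$,
$$\big|B_v(p,q)-B'_{\Lambda v}(\varphi_vp,\psi_vq)\big|\le K\max\{|p|,|q|,|\varphi_vp|,|\psi_vq|\}^{2+\alpha}.\tag{1}$$

Let $\Omega\subset T^1M$ be the set of points with a neighborhood on which $\Lambda$ is of class $C^1$ and preserves $\omega$ and $d\omega$. This set is open and invariant under the flow.

**Proposition 2.2:** *There is $r_1>0$ with the following property. Suppose that for some $v$ and some $r\le r_1$ we have $|\varphi_vp|<r^{1-\alpha/4}$ and $|\psi_vq|<r^{1-\alpha/4}$ whenever $|p|,|q|\le r$. Then $v\in\Omega$.*

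*Proof:* The hypothesis holds, with the same $r$, on a neighborhood $U$ of the given point. Let $v$ now be any point of $U$. For $t\le r$ let $L(t)$ be the least number $L\ge1$ such that $\varphi_v$ and $\psi_v$ map the closed ball of radius $t$ into the closed ball of radius $Lt$. The letter $C$ denotes constants which depend only on $K$ and $n$.

Choose an orthonormal basis $(e_i)$ of $v^\perp$. Define linear maps $A:v^\perp\to(\Lambda v)^\perp$ and $R:(\Lambda v)^\perp\to v^\perp$ by
$$Ae_i=t^{-1}\varphi_v(te_i),\qquad Ry=t^{-1}\sum_jB'_{\Lambda v}\big(y,\psi_v(te_j)\big)e_j .$$
Write $L=L(t)$. Then $\|A\|\le CL$, and (1) gives $|R\varphi_v(p)-p|\le CL^3t^{1+\alpha}$ for $|p|\le t$. In particular $\|RA-{\rm Id}\|\le CL^3t^\alpha$.

Suppose that this last bound is at most $1/2$. Then $R$ is invertible, and $T_t=R^{-1}=A(RA)^{-1}$ has norm at most $CL$. Hence
$$|\varphi_v(p)-T_tp|\le CL^4t^{1+\alpha}\qquad(|p|\le t).\tag{2}$$
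For $|p|\le t/2$ we apply (2) to $p$ and to $2p$ and find $|\varphi_v(p)|\le\frac12|\varphi_v(2p)|+CL^4t^{1+\alpha}$. The same holds for $\psi_v$. Thus, as long as $L(t)^3t^\alpha$ is small,
$$L(t/2)\le L(t)\big(1+CL(t)^3t^\alpha\big).$$

By hypothesis $L(r)\le r^{-\alpha/4}$. If $r_1$ is small enough, induction on $k$ shows that
$$L(2^{-k}r)\le r^{-\alpha/4}\prod_{j<k}\big(1+8Cr^{\alpha/4}2^{-j\alpha}\big)\le2r^{-\alpha/4}$$
and that (2) holds at all scales $t=2^{-k}r$. Comparing (2) at consecutive scales gives $\|T_t-T_{t/2}\|=O(t^\alpha)$. So there is a linear map $T^u_v$ with
$$|\varphi_v(p)-T^u_vp|=O(|p|^{1+\alpha}),$$
uniformly for $v\in U$. Since $T^u_vp$ is the uniform limit of $t^{-1}\varphi_v(tp)$, it depends continuously on $v$. In the same way $\psi_v$ has a derivative $T^s_v$ at the origin which is continuous in $v$. Inserting $(tp,tq)$ into (1), dividing by $t^2$ and letting $t\to0$, we obtain
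$$B'_{\Lambda v}(T^u_vp,T^s_vq)=B_v(p,q).\tag{3}$$

Thus on $U$ the map $\Lambda$ has continuous derivatives along $W^{su}$, along $W^{ss}$ and along the flow. Let $D_v$ be their direct sum. A point $w$ near $v$ is joined to $v$ by three arcs of length $O(d(v,w))$, one in each of these foliations. We integrate the derivatives along the arcs and get, in local coordinates,
$$\Lambda w-\Lambda v=D_v(w-v)+o(d(v,w)).$$
Hence $\Lambda$ is of class $C^1$ on $U$.

Its differential preserves the generator of the flow and $\ker\omega=TW^{su}\oplus TW^{ss}$, so it preserves $\omega$. Both summands are isotropic for $d\omega$, so by (3) it preserves $d\omega$ as well. **q.e.d.**

## 3. Lyapunov exponents and regularity

Put $f=\Phi^1$. Let $\mu$ be any ergodic $f$-invariant probability measure on $T^1M$, and let $\mu'=\Lambda_*\mu$. We are going to show that $\mu(\Omega)=1$.

By the theorem of Oseledets ([B-P]), for almost every $v$ there are invariant splittings
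$$T_vW^{su}=\bigoplus_\lambda E^u_\lambda(v),\qquad T_vW^{ss}=\bigoplus_\lambda E^s_\lambda(v).$$
Here $df^k$ multiplies lengths in $E^u_\lambda$ by $e^{\lambda k+o(|k|)}$ and lengths in $E^s_\lambda$ by $e^{-\lambda k+o(|k|)}$. The norms of the associated projections grow subexponentially along the orbit. We regard both splittings as splittings of $v^\perp$.

Invariance of $B$ shows that $B(E^u_\lambda,E^s_\kappa)=0$ for $\lambda\neq\kappa$. So the same numbers $\lambda>0$ occur in both sums, and $B$ pairs $E^u_\lambda$ with $E^s_\lambda$ nondegenerately. We call these numbers the *exponents* of $\mu$. The following lemma is an instance of the classical Lyapunov–Perron method.

**Lemma 3.1:** *For almost every $v$ the following holds. For $s\in W^{ss}(v)$ and large $k$, let $q_k$ be the coordinate of $f^ks$ at $f^kv$.*

*a) If $s\ne v$, there is an exponent $\lambda$ such that both $q_k$ and its component in $E^s_\lambda$ have norm $e^{-\lambda k+o(k)}$.*

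*b) If $0\ne x\in E^s_\lambda(v)$, there is $s\in W^{ss}(v)$ with $q_k=df^kx+O(e^{-3\lambda k/2})$.*

*Proof:* In our charts the dynamics reads $q_{k+1}=A_kq_k+N_k(q_k)$. Here $A_k$ is the derivative of $f$, $N_k(0)=0$, and
$$|N_k(y)-N_k(z)|\le C(|y|+|z|)|y-z|.$$
For $j,k\ge0$ let $A^\lambda_{k,j}$ be the projection onto $E^s_\lambda(f^jv)$ followed by $df^{k-j}$. For every $\epsilon>0$ its norm is at most $C_\epsilon e^{-\lambda(k-j)+\epsilon(j+k)}$.

For a sequence $g=(g_j)_{j\ge k_0}$ and $\kappa>0$ put $\|g\|_\kappa=\sup_je^{\kappa j}|g_j|$. If this is finite, define
$$(G_\kappa g)_k=\sum_{\lambda\ge\kappa}\ \sum_{k_0\le j<k}A^\lambda_{k,j+1}g_j-\sum_{\lambda<\kappa}\ \sum_{j\ge k}A^\lambda_{k,j+1}g_j .$$
Then $z=G_\kappa g$ solves $z_{k+1}=A_kz_k+g_k$. For every $\kappa'<\kappa$ we have $\|z\|_{\kappa'}\le C\|g\|_\kappa$, with $C$ independent of $k_0$.

For a) let $\lambda=-\limsup\frac1k\log|q_k|$. This number is positive, and it is finite because $f^{-1}$ is Lipschitz. The sequence $z=G_{7\lambda/4}N(q)$ is $O(e^{-3\lambda k/2})$. Hence $q-z$ is a solution of the linear equation with the same upper rate of decay as $q$. So $\lambda$ is an exponent, and the slowest nonzero component of $q-z$ lies in $E^s_\lambda$. This shows a).

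For b) put $x_k=df^kx$. If $k_0$ is large, the map
$$z\mapsto G_{7\lambda/4}\big(N_j(x_j+z_j)\big)_{j\ge k_0}$$
is a contraction of the unit ball of $\|\cdot\|_{3\lambda/2}$ into itself. For its fixed point $z$, the sequence $x_k+z_k$ consists of the coordinates of an orbit. **q.e.d.**

We call the exponent in a) the *rate* $\lambda(s)$ of $s$, and we write $\lambda'(s)$ for the rate of $\Lambda s\in W^{ss}(\Lambda v)$. Using $f^{-1}$ we define $\lambda(u)$ and $\lambda'(u)$ for $u\in W^{su}(v)-\{v\}$. Some sets below are defined by the existence of points in a leaf. They are projections of Borel sets and hence $\mu$-measurable.

**Lemma 3.2:** *Let $\lambda$ be an exponent of $\mu'$ and let $\pi_\lambda$ be the Oseledets projection onto $E'^u_\lambda$. Assume that for almost every $v$, every $s\in W^{ss}(v)$ with $\lambda'(s)=\lambda$ satisfies $\lambda(s)\ge\lambda$. Then for every $\epsilon>0$ and almost every $v$, all sufficiently small $p\ne0$ satisfy*
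$$|\pi_\lambda\varphi_v(p)|\le\rho^{-\epsilon}\big(|p|+\rho^{1+\alpha}\big),\qquad\text{where }\rho=\max\{|p|,|\varphi_v(p)|\}.\tag{4}$$

*Proof:* We may assume that $\epsilon$ is small. Put $\eta=\epsilon/8$. For a typical point $w$ choose a basis $(x^i)$ of $E'^s_\lambda(\Lambda w)$. Lemma 3.1 b), applied to $N$, gives points $s^i\in W^{ss}(w)$ such that the coordinate of $\Lambda f^ks^i$ is
$$\bar q^i_k=df^kx^i+O(e^{-3\lambda k/2}).$$
Let $q^i_k$ be the coordinate of $f^ks^i$, so that $\bar q^i_k=\psi_{f^kw}(q^i_k)$. By assumption $\lambda(s^i)\ge\lambda$.

For every unstable vector $y$ at $\Lambda f^kw$ we have $B'(y,df^kx^i)=B'(df^{-k}\pi_\lambda y,x^i)$. Hence for all large $k$ and all such $y$,
$$|q^i_k|,\,|\bar q^i_k|\le e^{-(1-\eta)\lambda k},\qquad\max_i|B'(y,\bar q^i_k)|\ge e^{-(1+\eta)\lambda k}|\pi_\lambda y|-e^{-5\lambda k/4}|y|.\tag{5}$$
Thus there are a number $k_1$ and a set $Z$ of positive measure such that every $w\in Z$ admits points $s^i$ for which (5) holds for all $k\ge k_1$.

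By the ergodic theorem, for almost every $v$ the set of times $k>0$ with $f^{-k}v\in Z$ has a positive density. So the ratio of consecutive such times tends to 1. As $p\to0$ we can therefore choose such a time $k$ with $e^{-\lambda k}=\rho^{1+o(1)}$.

We use (5) with $w=f^{-k}v$ and $y=\varphi_v(p)$, and (1) with $q=q^i_k$. For small $p$ this gives
$$\rho^{1+2\eta}|\pi_\lambda y|\le\rho^{9/4-\eta}+|p|\,\rho^{1-2\eta}+K\rho^{(1-2\eta)(2+\alpha)}.$$
Since $\alpha\le1/4$, it follows that $|\pi_\lambda y|\le(K+1)\rho^{-7\eta}(|p|+\rho^{1+\alpha})$. This implies (4) for small $p$. **q.e.d.**

The lemma remains true if we exchange $M$ and $N$, and also if we reverse time and exchange the two foliations.

**Lemma 3.3:** *For almost every $v$ we have $\lambda(s)=\lambda'(s)$ and $\lambda(u)=\lambda'(u)$ for all $s\in W^{ss}(v)-\{v\}$ and all $u\in W^{su}(v)-\{v\}$.*

*Proof:* Suppose not. There are only finitely many possible rates. Consider the pairs $\lambda<\kappa$ which occur, for a set of $v$ of positive measure, as the two rates of a point of $W^{ss}(v)$ or $W^{su}(v)$, in either order. Choose such a pair with $\lambda$ minimal. By the symmetries just mentioned we may assume that it is realized by points $u\in W^{su}(v)$ with $\lambda'(u)=\lambda$ and $\lambda(u)=\kappa$.

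Since $\lambda$ is minimal, the assumption of Lemma 3.2 holds for $\lambda$. Choose $\epsilon>0$ with
$$(1+\epsilon)\lambda<\min\{\kappa,(1+\alpha)\lambda\}.$$
On some set of positive measure, (4) holds for all $p\neq0$ in a ball of fixed radius. Choose $v$ and $u$ as above such that $f^{-k}v$ lies in this set for infinitely many $k>0$.

For these $k$ let $p$ be the coordinate of $f^{-k}u$ at $f^{-k}v$. By Lemma 3.1 a) we have $|p|=e^{-\kappa k+o(k)}$, while $\rho$ and $|\pi_\lambda\varphi_{f^{-k}v}(p)|$ are both equal to $e^{-\lambda k+o(k)}$. For large $k$ this contradicts (4). **q.e.d.**

*Proof of Theorem B:* By Lemma 3.3, Lemma 3.2 applies to every exponent of $\mu'$. Take $\epsilon=\alpha/8$ and sum (4) over the exponents. For almost every $v$ and small $p$, the vector $y=\varphi_v(p)$ then satisfies either $|y|\le|p|$ or
$$|y|^{1+\epsilon}\le n\big(|p|+|y|^{1+\alpha}\big).$$
In both cases $|y|\le(2n|p|)^{1/(1+\epsilon)}$ once $p$ is small. The same holds for $\psi_v$. Since $1/(1+\epsilon)>1-\alpha/4$, the hypothesis of Proposition 2.2 holds at $v$ for all small $r$. Hence $\mu(\Omega)=1$.

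The set $T^1M-\Omega$ is compact and $f$-invariant, and we have just seen that it carries no ergodic probability measure. So it is empty. The same argument applies to $\Lambda^{-1}$. **q.e.d.**

The total mass of $\omega\wedge(d\omega)^{n-1}$ is the volume of the base times a constant which depends only on $n$. Therefore:

**Corollary 3.4:** *Closed negatively curved manifolds with the same marked length spectrum have the same volume.*

## 4. Smooth structures

We first recall what we need from smoothing theory ([K-S], Essays I, IV and V).

Let $E,E'$ be vector bundles over a finite complex $Z$. An isomorphism $\theta:E\to E'$ of the underlying topological bundles with zero section defines an element of the group $[Z,Top/O]$. This element is natural under pull-back, and it vanishes if $\theta$ is isotopic to a linear isomorphism.

A homeomorphism $H:V\to W$ of closed smooth manifolds induces an isomorphism of tangent microbundles. Up to isotopy this determines a topological isomorphism $TV\to H^*TW$, and hence a class $\sigma(H)\in[V,Top/O]$. If $m=\dim V\ge5$, the following holds.

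1. If $H_i:V\to W_i$ $(i=0,1)$ satisfy $\sigma(H_0)=\sigma(H_1)$, then $H_1\circ H_0^{-1}$ is homotopic to a diffeomorphism.
2. Let $c:V\to S^m$ collapse the complement of a disc. There is an isomorphism $\Theta_m\cong\pi_m(Top/O)$ under which the standard homeomorphism $V\to V\#\Sigma$ has the class $c^*\Sigma$.
3. The space $Top/O$ is 2-connected, and there is a 7-connected map $Top/O\to K(\mathbf Z/2,3)$. In particular $[V,Top/O]=H^3(V;\mathbf Z/2)$ if $m=5$.

We also use the theorem of Farrell and Jones ([F-J2]): a homotopy equivalence between closed nonpositively curved manifolds of dimension at least 5 is homotopic to a homeomorphism.

The next lemma rests on the Alexander trick in exponential coordinates. The use of the exponential map and of the unit tangent bundle in such questions goes back to Farrell and Hsiang ([F-H]) and to Farrell and Jones.

**Lemma 4.1:** *Let $H:V\to W$ be a homeomorphism of closed nonpositively curved manifolds, with a lift $\tilde H:\tilde V\to\tilde W$. Use $\tilde H$ to identify both deck groups with $\Gamma$. Let $Q:Z\to V$ be a map from a finite complex, and let $\tilde Z$ be the induced $\Gamma$-cover of $Z$. Suppose that there are $C^1$-diffeomorphisms $F_z:\tilde V\to\tilde W$ $(z\in\tilde Z)$ such that:*

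*i) $F_z$ depends continuously on $z$ in the topology of locally uniform $C^1$-convergence;*

*ii) $F_{\gamma z}=\gamma F_z\gamma^{-1}$ for all $\gamma\in\Gamma$;*

*iii) $d(F_zx,\tilde Hx)$ is bounded independently of $z$ and $x$.*

*Then $Q^*\sigma(H)=0$.*

*Proof:* For $x\in\tilde V$ define a homeomorphism
$$\theta_x=\exp_{\tilde Hx}^{-1}\circ\tilde H\circ\exp_x:T_x\tilde V\to T_{\tilde Hx}\tilde W.$$
These maps descend to a topological bundle isomorphism $\theta:TV\to H^*TW$. Its germ along the zero section is the microbundle map of $H$, so $\theta$ represents $\sigma(H)$.

For $z\in\tilde Z$ lying over $x$ put
$$D_z=\exp_{\tilde Hx}^{-1}\circ F_z\circ\exp_x,\qquad g_z=\exp_x^{-1}\circ F_z^{-1}\circ\tilde H\circ\exp_x .$$
Then $\theta_x=D_z\circ g_z$, and $D_z$ is a $C^1$-diffeomorphism.

By iii), and since $\tilde H$ is a quasi-isometry, there is $R>0$ such that all the maps $F_z^{-1}\circ\tilde H$ move points by at most $R$. In nonpositive curvature $\exp_x^{-1}$ is 1-Lipschitz. So $g_z$ moves the points of the Euclidean space $T_x\tilde V$ by at most $R$. Hence the homeomorphisms $y\mapsto tg_z(y/t)$, $0<t\le1$, converge uniformly to the identity as $t\to0$. Composing them with $D_z$ and subtracting the value at the origin, we obtain an isotopy from $\theta_x$ to $D_z-D_z(0)$.

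We continue this isotopy by the maps $y\mapsto t^{-1}(D_z(ty)-D_z(0))$. As $t\to0$ they converge to the linear isomorphism $dD_z(0)$. By i) the whole isotopy is continuous in $(z,t)$, and by ii) it is equivariant. So it descends to an isotopy from $Q^*\theta$ to a vector bundle isomorphism. **q.e.d.**

Let now $M$ and $N$ be as in Theorem A, and let $\Lambda:T^1\tilde M\to T^1\tilde N$ be the $\Psi$-equivariant conjugacy. For $v\in T^1\tilde M$ define
$$F_v:\tilde M\to\tilde N,\qquad F_v(x)=P\Lambda\big(-\nabla\beta_v(x)\big).$$
This map depends only on the forward endpoint of $v$ in the ideal boundary.

**Proposition 4.2:** *If a homeomorphism $H:M\to N$ induces $\Psi$, then the pull-back of $\sigma(H)$ to $T^1M$ vanishes. If a homeomorphism $H:M\times S^1\to N\times S^1$ induces $\Psi\times{\rm Id}$, then the pull-back of $\sigma(H)$ to $T^1M\times S^1$ vanishes.*

*Proof:* The map $x\mapsto-\nabla\beta_v(x)$ is a diffeomorphism of $\tilde M$ onto the weak stable leaf of $v$. By Theorem B, $\Lambda$ maps this leaf $C^1$-diffeomorphically onto the weak stable leaf of $\Lambda v$. The latter is mapped diffeomorphically onto $\tilde N$ by $P$. So $F_v$ is a $C^1$-diffeomorphism.

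The gradient and the Hessian of $\beta_v$ at $x$ are continuous in $(v,x)$, and $d\Lambda$ is continuous. This gives i) of Lemma 4.1. Property ii) follows from the equivariance of $\Lambda$. If we choose the lift $\tilde H$ to be $\Psi$-equivariant, then $w\mapsto d(P\Lambda w,\tilde HPw)$ descends to a continuous function on the compact space $T^1M$. This gives iii), and Lemma 4.1 yields the first statement.

For the second statement we apply Lemma 4.1 in the same way to the diffeomorphisms $F_v\times{\rm Id}:\tilde M\times\mathbf R\to\tilde N\times\mathbf R$. **q.e.d.**

It remains to determine what is lost in passing to the unit tangent bundle.

**Lemma 4.3:** *If $\sigma\in[M,Top/O]$ pulls back to zero on $T^1M$, then $\sigma=c^*(\chi(M)\tau)$ for some $\tau\in\pi_n(Top/O)$.*

*Proof:* Pull $\sigma$ back to the unit disc bundle $DM$. By the homotopy extension property, the result is homotopic to a map $S:DM\to Top/O$ which is constant on $T^1M$.

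Choose a vector field with finitely many zeros, all in the interior of an embedded disc $D\subset M$. Rescale it to a section $X$ of $DM$ which has length one outside the interior of $D$. Then $\sigma$ is represented by $S\circ X$, and this map is constant outside $D$.

Trivialize $DM$ over $D$ and contract the base $D$ to its center $x$. This deforms the map $D/\partial D\to Top/O$ defined by $S\circ X$ to a composition
$$D/\partial D\longrightarrow D_xM/\partial D_xM\longrightarrow Top/O.$$
The first map has degree $\chi(M)$ by the Poincaré–Hopf theorem. We take for $\tau$ the class of the second. **q.e.d.**

*Proof of Theorem A:* The volumes agree by Corollary 3.4. By the theorem of Moser ([M]), which applies equally to densities, every diffeomorphism between closed Riemannian manifolds of equal volume is isotopic to a volume preserving one. So it suffices to find diffeomorphisms in the required homotopy classes.

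For $n=3$ both manifolds admit hyperbolic metrics by geometrization, and Mostow rigidity provides the diffeomorphism.

Let $n\ge5$. By [F-J2], $\Psi$ is induced by a homeomorphism $H:M\to N$. By Proposition 4.2, Lemma 4.3 and fact 2 above, there is $\Sigma\in\chi(M)\cdot\Theta_n$ such that $\sigma(H)$ equals the class of the standard homeomorphism $H_0:M\to M\#\Sigma$. By fact 1, $H\circ H_0^{-1}$ is homotopic to a diffeomorphism $M\#\Sigma\to N$. This proves b). If $n$ is odd, then $\chi(M)=0$, and we obtain a).

Let $n=4$. The manifolds $M\times S^1$ and $N\times S^1$ are nonpositively curved, so by [F-J2] the isomorphism $\Psi\times{\rm Id}$ is induced by a homeomorphism $H$. By fact 3 we may regard $\sigma(H)$ as an element of $H^3(M\times S^1;\mathbf Z/2)$. The Gysin sequence of the 3-sphere bundle $T^1M\times S^1\to M\times S^1$ shows that pull-back is injective on this group. Hence $\sigma(H)=0$ by Proposition 4.2, and $H$ is homotopic to a diffeomorphism by fact 1. This proves c). **q.e.d.**

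*Remark:* The class $\tau$ in Lemma 4.3 comes from the $(n-1)$-sphere of diffeomorphisms $F_v$ with $v$ in a single fibre of $T^1\tilde M$. If $\tau$ always vanishes, then a) holds in every dimension $n\ge5$. We have not been able to decide this.
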